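# Clustering poles and thermal Griffiths singularities in the dilute Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Griffiths showed in 1969 that a randomly diluted Ising ferromagnet is singular in the magnetic field at temperatures where it is not ordered. We ask whether its zero-field free energy is singular in the temperature. The poles that decide this question cluster at the real axis, so that none of them dominates and their contributions might cancel. We locate such poles by a critical many-sources construction and exclude cancellation by a contour integral. On $\mathbb Z^d$, $d\ge2$, for every density below the percolation threshold outside a set of Hausdorff dimension zero, we prove that the quenched free energy is infinitely differentiable, is analytic above the critical temperature of the undiluted model, and is analytic at no temperature at or below it.

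## 1 Introduction

The poles of a generating function govern the size of its coefficients. If $\sum_{m\ge1}b_mz^{m-1}$ has partial fractions $w_j/(z_j-z)$, then

$$b_m=\sum_j w_jz_j^{-m}. \tag{1.1}$$

When one pole is strictly closer to the origin than the others, its term describes $b_m$ for large $m$ [10]. Janssen and van Leeuwaarden [13] studied a case in which this dominant pole approximation breaks down: a critically loaded queue fed by many sources, whose poles crowd together at $z=1$. They first found the scale on which the poles cluster. They then treated the whole cluster by contour integrals, along curves that pass between the poles. We study a question about disordered magnets, in which poles crowd at every point of an interval.

**A dilute magnet and its Griffiths phase.** Keep each edge, or each vertex, of $\mathbb Z^d$ independently with probability $p$, and consider the Ising model on the resulting graph. Let $p_c$ be the percolation threshold and $\beta_c$ the critical inverse temperature of the undiluted model. For $p<p_c$ all clusters are finite and the system never orders. Griffiths [11] showed that, for $\beta>\beta_c$, rare large clusters nevertheless make the magnetization non-analytic in the field at zero field; see also [22]. This range of temperatures is called the Griffiths phase. Smoothness results for it are given in [8], and the physics literature is reviewed in [23].

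The argument of Griffiths rests on the Lee–Yang theorem, which places all zeros in the field variable on one line. That theorem has no counterpart in the temperature variable. We know of no proof that the zero-field free energy of this model has a singularity at even one finite $\beta$. For the undiluted model, the free energy is analytic away from $\beta_c$ [17]; see [5] for the magnetization. For layered disorder, essential singularities at a single point have been established in a continuum approximation of the McCoy–Wu model [4] and in a dimer model [16].

We show that, for the dilute model,

$$\{\beta\ge0:\ \text{the zero-field free energy is not analytic at }\beta\}=[\beta_c,\infty). \tag{1.2}$$

This holds in every dimension $d\geq2$, for all $p\in(0,p_c)$ outside a set of Hausdorff dimension zero. Joint analyticity in $(\beta,p)$ fails on all of $[\beta_c,\infty)\times[0,p_c)$, without exception. We do not prove that the exceptional set is empty, and we make no claim of non-analyticity for $p\ge p_c$.

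**What can replace the dominant pole?** Put $t=\tanh\beta$. The poles in our problem are the zeros in $t$ of the partition functions of finite clusters. To see how these can approach a given $t_0\in(0,1)$, join two vertices by $n$ paths of length $\ell$. The partition function is proportional to $(1+t^\ell)^n+(1-t^\ell)^n$, which vanishes when

$$n\ln\frac{1+t^\ell}{1-t^\ell}=\pi i(2j+1).$$

Regard each path as a weak source of correlation, and tune the number of sources so that $nt_0^\ell\to1$. For fixed $j\ge0$ and $k\in\mathbb Z$ there is then a zero at

$$t=t_0\Big(1+\frac{\ln(\pi(j+\frac12))+\pi i(k+\frac12)+o(1)}{\ell}\Big). \tag{1.3}$$

This is the analogue of the cluster in [13, Lemma 3.1]. Such graphs were used by Sokal [21] to study chromatic roots. They do not fit into $\mathbb Z^d$, so we replace the two vertices by large boxes, which is possible when $\beta>\beta_c$. To avoid estimates on the boxes at complex temperature, we use a normal families argument of the kind that Peters and Regts [18] applied to the hard-core model.

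Clustering alone does not produce a singularity. Wolff's series $\sum_jr_j^2/(z-z_j)$, taken over a packing of the unit disc by discs with centres $z_j$ and radii $r_j$, equals $1/z$ for $|z|>1$ [24]. Yet its weights are positive and its poles accumulate on the whole unit circle.

We exclude this behavior by expanding in $p$. At the lowest order at which poles enter a given disc, all of them carry the same sign, and a contour integral counts them. A potential-theoretic argument, of the kind used for separately analytic functions [20], carries the conclusion from $p=0$ to positive $p$.

**Outline of the paper.** Section 2 defines the model and lists the known results that we use. Section 3 states the results and assembles the main theorem. Section 4 excludes cancellation among the poles. Section 5 treats high temperatures and random signs. The clustering lemma is proved in the appendix.

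## 2 Model description and preliminaries

Let $d\ge2$. For a finite graph $G=(V,E)$, the zero-field partition function is

$$\sum_{\sigma\in\{\pm1\}^V}\exp\Big(\beta\sum_{xy\in E}\sigma_x\sigma_y\Big)=2^{|V|}(\cosh\beta)^{|E|}P_G(t),$$

where

$$P_G(t)=2^{-|V|}\sum_\sigma\prod_{xy\in E}(1+t\sigma_x\sigma_y). \tag{2.1}$$

The coefficient of $t^j$ in $P_G$ counts the sets of $j$ edges in which all degrees are even. Hence $1\le P_G\le2^{|E|}$ on $[0,1]$. Also, $P_G$ is the product of the polynomials of the components of $G$. We write $\langle\cdot\rangle_G$ for the Gibbs expectation with free boundary conditions, $t_c=\tanh\beta_c$, and $\Lambda_N=[-N,N]^d\cap\mathbb Z^d$.

We treat bond and site dilution together. A *cell* is an edge in the first case and a vertex in the second, and each cell is kept independently with probability $p$. In the site model an edge is present when both its endpoints are kept. With $G_N$ the part of the random graph inside $\Lambda_N$, put

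$$f(t,p)=\lim_{N\to\infty}|\Lambda_N|^{-1}\,\mathbb E_p\ln P_{G_N}(t). \tag{2.2}$$

The quenched free energy differs from $f(\tanh\beta,p)$ by a linear combination of $1$ and $\ln\cosh\beta$ with coefficients polynomial in $p$. It therefore suffices to study $f$.

An *animal* $A$ is a finite connected non-empty set of cells, taken up to translation. Let $|A|$ be its number of cells, $\partial A$ the set of other cells adjacent to it, and $P_A$ the polynomial of its graph. Then $\deg P_A\le d|A|$ and $|\partial A|\le4d|A|$. There are at most $C^k$ animals of size $k$. Every finite connected induced subgraph of $\mathbb Z^d$ with at least one edge is the graph of an animal in both models.

For $p<p_c$ we have

$$f(t,p)=\sum_Aw_A(p)\ln P_A(t),\qquad w_A(p)=p^{|A|}(1-p)^{|\partial A|}. \tag{2.3}$$

To see this, share the term $\ln P$ of each cluster equally among its vertices. The shares are bounded and all clusters are finite, so the boundary of $\Lambda_N$ is negligible in (2.2).

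We use the Griffiths and FKG inequalities, basic properties of the random-cluster representation [12], and the following four results.

**(a)** For $p<p_c$ the size of the cluster of the origin has an exponential tail [1, 14]. In particular, $\sum_{|A|=k}w_A(p)\le Ce^{-ck}$, with $C,c>0$ depending on $p$.

**(b)** For $\beta<\beta_c$, the magnetization with plus boundary conditions satisfies $\langle\sigma_0\rangle^+_{\Lambda_N}\le Ce^{-cN}$ [2, 9].

**(c)** For a ferromagnet on a finite graph, take fields $h:V\to[-\infty,\infty]$ and $h':V\to[0,\infty]$ that are not both infinite at any vertex. Then, for every vertex $y$ [6, Theorem 1.1],

$$\langle\sigma_y\rangle_{h+h'}-\langle\sigma_y\rangle_{h-h'}\le\langle\sigma_y\rangle_{h'}-\langle\sigma_y\rangle_{-h'}.$$

**(d)** For $d\ge3$ and $\beta>\beta_c$ there is an $L$ such that the slabs $S_N=[-N,N]^2\times[-L,L]^{d-2}$ satisfy $\liminf_{N}\min_{x\in S_N}\langle\sigma_0\sigma_x\rangle_{S_N}>0$ [3].

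The first part of the next lemma is the argument of Kesten [14].

**Lemma 2.1.**

(i) *There is an open set $W\subset\mathbb C$ containing $[0,p_c)$ on which $\sum_A|A|\,|w_A(p)|$ converges locally uniformly.*

(ii) *For $p<p_c$ the function $f(\cdot,p)$ is infinitely differentiable on $(0,1)$. On each compact subinterval, $|\partial_t^mf|\le C^{m+1}(m!)^2$.*

*Proof.* (i) Let $p_0\in(0,p_c)$, $|p-p_0|\le\varepsilon$ and $|A|=k$. Then

$$|w_A(p)|\le w_A(p_0)\Big(1+\frac\varepsilon{p_0}\Big)^k\Big(1+\frac\varepsilon{1-p_0}\Big)^{4dk},$$

and (a) gives convergence for small $\varepsilon$. Near $p=0$ use the bound $C^k$ on the number of animals.

(ii) If $|A|=k$, $|t|\le1$ and $|\arg t|\le1/(dk)$, then $\operatorname{Re}P_A(t)\ge1$ and $|P_A(t)|\le2^{dk}$. Thus $|\ln P_A|\le Ck$ on a disc of radius $c/k$ around each point of the subinterval. Cauchy's estimate gives $|\partial_t^m\ln P_A|\le m!\,(Ck)^{m+1}$. Now sum over $A$, using (a). ∎

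## 3 Overview and results

Two lemmas determine where the zeros approach the real axis. The first, proved in the appendix, shows that clustering on the scale of (1.3) occurs inside the lattice.

**Lemma 3.1.** *Let $t_0\in(t_c,1)$. There is a constant $C$ such that, for every sufficiently large even $\ell$, some polynomial $P_G$ has a zero within distance $C/\ell$ of $t_0$. Here $G$ is a connected induced subgraph of $\mathbb Z^d$, consisting of two boxes joined by $\lceil t_0^{-\ell}\rceil$ paths of length $\ell$ and at most one further path.*

The second is proved in Subsection 5.1.

**Lemma 3.2.** *Every $t_0\in[0,t_c)$ has a complex neighborhood on which $P_G\ne0$ for all finite subgraphs $G$ of $\mathbb Z^d$.*

We now express analyticity in terms of coefficients. Fix an interval $I=[t_*-r,t_*+r]\subset(t_c,1)$ with $r>0$, and for $m\ge1$ let

$$b_m(p)=-\frac m\pi\int_0^\pi f(t_*+r\cos\theta,p)\cos m\theta\,d\theta. \tag{3.1}$$

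If $f(\cdot,p)$ is analytic at every point of $I$, then $\theta\mapsto f(t_*+r\cos\theta,p)$ is analytic and periodic, so that

$$\limsup_{m\to\infty}|b_m(p)|^{1/m}<1. \tag{3.2}$$

For $\zeta\in\mathbb C\setminus I$, let $z(\zeta)$ be the solution of $t_*+\frac r2(z+z^{-1})=\zeta$ with $|z|>1$. The coefficients (3.1) have the form (1.1).

**Lemma 3.3.** *For $p\in[0,p_c)$,*

$$b_m(p)=\sum_Aw_A(p)\sum_{\zeta:\,P_A(\zeta)=0}z(\zeta)^{-m}, \tag{3.3}$$

*where zeros are counted with multiplicity. The right-hand side is holomorphic on $W$. On compact subsets of $W$ it is bounded uniformly in $m$.*

By Lemma 3.1 the poles $z(\zeta)$ accumulate on the unit circle, while none lies on it. So (3.3) has no dominant term. Write $b_m(p)=\sum_kb_{m,k}p^k$ near $p=0$. Each order in $p$ involves only finitely many poles, and we prove the following in Subsection 4.1.

**Proposition 3.4.** *For every $R>1$ there is a $k$ such that $\limsup_{m\to\infty}|b_{m,k}|^{1/m}>1/R$.*

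In Subsection 4.2 we transfer this to positive densities. Call a set *polar* if it is contained in a countable union of compact sets of logarithmic capacity zero. Such a set has Hausdorff dimension zero.

**Proposition 3.5.** *The set $\mathcal E_I$ of those $p\in(0,p_c)$ for which (3.2) holds is polar.*

Together these give the main result.

**Theorem 3.6.** *Consider bond or site dilution on $\mathbb Z^d$, $d\ge2$.*

(i) *For every $p\in[0,1]$, the function $f(\cdot,p)$ is analytic on $[0,t_c)$. For $p<p_c$ it is infinitely differentiable on $[0,1)$.*

(ii) *There is a polar set $\mathcal E$ such that, for every $p\in(0,p_c)\setminus\mathcal E$, the function $f(\cdot,p)$ is analytic at no point of $[t_c,1)$.*

(iii) *The function $f$ is jointly analytic at $(t,p)\in[0,1)\times[0,p_c)$ if and only if $t<t_c$.*

*Proof.* (i) Take a disc centred at $t_0<t_c$ as in Lemma 3.2. On it, $\ln P_G$ is holomorphic, has real part at most $C|E|$, and is non-negative at $t_0$. The Borel–Carathéodory inequality gives

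$$|\ln P_G|\le C'|E| \tag{3.4}$$

on a smaller disc, uniformly in $G$. By Vitali's theorem the limit (2.2) is holomorphic there. Smoothness on $(0,1)$ is Lemma 2.1(ii).

(ii) Let $\mathcal E$ be the union of the sets $\mathcal E_I$ over all intervals $I\subset(t_c,1)$ with rational endpoints. It is polar by Proposition 3.5. The set of points at which a function is analytic is open. So if $f(\cdot,p)$ is analytic at a point of $[t_c,1)$, it is analytic on some such $I$, and $p\in\mathcal E$ by (3.2).

(iii) For $t<t_c$, combine (2.3), (3.4) and Lemma 2.1(i). For $t\ge t_c$, joint analyticity would make $f(\cdot,p)$ analytic at $t$ for an interval of values of $p$. This contradicts (ii). ∎

**Corollary 3.7.** *For $p\in(0,p_c)\setminus\mathcal E$, the Taylor series of $f(\cdot,p)$ has radius of convergence zero at all points of a dense $G_\delta$ subset of $(t_c,1)$.*

*Proof.* For $j\ge1$, the set of $t\in(t_c,1)$ with $|\partial_t^mf(t,p)|\le j^{m+1}m!$ for all $m$ is relatively closed. It has empty interior, because $f(\cdot,p)$ would be analytic on any interval that it contained. Apply Baire's theorem. ∎

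## 4 Non-analyticity through contour integration

### 4.1 The poles of lowest order

#### 4.1.1 Proof of Lemma 3.3

The polynomial $P_A$ has no zeros on $I$. For any zero $\zeta$,

$$t_*+r\cos\theta-\zeta=-\frac r2\,z(\zeta)\Big(1-\frac{e^{i\theta}}{z(\zeta)}\Big)\Big(1-\frac{e^{-i\theta}}{z(\zeta)}\Big).$$

Take the product over the zeros and choose logarithms that are continuous in $\theta$. This gives

$$\ln P_A(t_*+r\cos\theta)=\text{const}-2\sum_{m\ge1}\frac{\cos m\theta}m\sum_\zeta z(\zeta)^{-m}.$$

The series (2.3) converges uniformly on $I$, so termwise integration in (3.1) yields (3.3). The inner sum in (3.3) has modulus at most $d|A|$. The remaining claims therefore follow from Lemma 2.1(i). ∎

#### 4.1.2 Proof of Proposition 3.4

Let $c_{A,k}$ be the coefficient of $p^k$ in $w_A(p)$. Then $c_{A,k}=0$ for $|A|>k$, and $c_{A,k}=1$ for $|A|=k$. By (3.3), for $|z|<1$,

$$B_k(z):=\sum_{m\ge1}b_{m,k}z^{m-1}=\sum_{|A|\le k}c_{A,k}\sum_{\zeta:\,P_A(\zeta)=0}\frac1{z(\zeta)-z}. \tag{4.1}$$

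The right-hand side is a finite sum, so $B_k$ is rational.

Fix $R>1$. We have $|z(\zeta)|\to1$ as $\zeta\to t_*$. By Lemma 3.1 with $t_0=t_*$, some animal therefore has a zero with $|z(\zeta)|<R$. Let $k$ be the least size of such an animal.

Choose $R'<R$ larger than all the moduli $|z(\zeta)|<R$ that occur in (4.1). The circle $|z|=R'$ passes between these points and all the other points $z(\zeta)$ in (4.1). By the choice of $k$, the animals with $|A|<k$ have no poles inside it. These are the only animals whose coefficients $c_{A,k}$ can be negative. Hence

$$-\frac1{2\pi i}\int_{|z|=R'}B_k(z)\,dz=\sum_{|A|=k}\#\{\zeta:P_A(\zeta)=0,\ |z(\zeta)|<R\}\ge1. \tag{4.2}$$

So $B_k$ has a pole in $|z|<R$, and its power series has radius of convergence less than $R$. ∎

### 4.2 Passing to positive densities

We prove Proposition 3.5. For integers $j>2/p_c$, the sets

$$K_j=\big\{p\in[1/j,\,p_c-1/j]:\ |b_m(p)|\le je^{-m/j}\text{ for all }m\ge1\big\}$$

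are compact, and they cover $\mathcal E_I$. Suppose that one of them, $K=K_j$, has positive capacity.

Take an open rectangle $D$ that contains $[0,p_c-1/j]$ and has its closure in $W$. By Lemma 3.3 there is an $M\ge1$ such that $|b_m|\le M$ on $\overline D$ for all $m$.

The set $D\setminus K$ is connected. Let $\omega(p)$ be the harmonic measure of $K$ in this domain, seen from $p$. Because $K$ has positive capacity, $\omega$ is a strictly positive harmonic function. The two-constants theorem [19, Chapter 4], applied to the subharmonic function $\ln|b_m|$, gives

$$\ln|b_m(p)|\le\ln(jM)-\frac mj\,\omega(p),\qquad p\in D\setminus K. \tag{4.3}$$

Choose $\rho>0$ so small that the disc $|p|\le\rho$ lies in $D\setminus K$. Let $\omega_0>0$ be the minimum of $\omega$ on this disc. Cauchy's estimate and (4.3) give

$$|b_{m,k}|\le jM\rho^{-k}e^{-\omega_0m/j}\qquad\text{for all }m\text{ and }k.$$

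The rate of decay in $m$ does not depend on $k$. This contradicts Proposition 3.4 with $R=e^{\omega_0/j}$. Thus every $K_j$ has capacity zero. ∎

## 5 High temperatures and random signs

### 5.1 Connection with complete analyticity

Lemma 3.2 is an instance of the principle of Dobrushin and Shlosman [7] that strong spatial mixing excludes zeros; see also [15]. Ding, Song and Sun [6] derived the required mixing from (b) and (c). We include a proof because we need uniformity over all subgraphs.

*Proof of Lemma 3.2.* We work in the variable $\beta$. Fix $\beta_0\in[0,\beta_c)$ and a finite subgraph $G$. A *pinning* $\tau$ fixes the spins at some vertices, and the other vertices are *free*. Let $Z_\beta(\tau)$ be the partition function restricted to $\tau$. When it is non-zero, let $\mu_\beta(\cdot\mid\tau)$ be the normalized complex measure.

Let $R\ge3$ be an integer, to be chosen below, and put $b=2d(2R+1)^{d-1}$. We find a $\delta>0$, independent of $G$, such that for $|\beta-\beta_0|\le\delta$, every pinning $\tau$ and every free vertex $x$,

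$$Z_\beta(\tau)\ne0,\qquad\Big|\frac{\mu_\beta(\sigma_x=\pm1\mid\tau)}{\mu_{\beta_0}(\sigma_x=\pm1\mid\tau)}-1\Big|\le\frac1b. \tag{5.1}$$

The proof is by induction on the number of free vertices. If there are none, $Z_\beta(\tau)$ is a single exponential.

Otherwise let $x$ be free, and let $\tau^\pm$ extend $\tau$ by $\sigma_x=\pm1$. By induction $Z_\beta(\tau^+)\ne0$, and

$$q_\beta:=\frac{Z_\beta(\tau^-)}{Z_\beta(\tau^+)}=\mu_\beta(g_\beta\mid\tau^+),\qquad g_\beta=\exp\Big(-2\beta\sum_{y\sim x}\sigma_y\Big).$$

We have $Z_\beta(\tau)=Z_\beta(\tau^+)(1+q_\beta)$, and the two probabilities in (5.1) are $1/(1+q_\beta)$ and $q_\beta/(1+q_\beta)$. Moreover, $q_{\beta_0}\in[e^{-4d\beta_0},e^{4d\beta_0}]$. So there is a $\kappa>0$, depending only on $d$ and $\beta_0$, such that (5.1) follows from

$$|q_\beta-q_{\beta_0}|\le\kappa/b. \tag{5.2}$$

Let $Y$ be the set of free vertices at sup-distance exactly $R$ from $x$, so that $|Y|\le b$. For a spin configuration $\xi$ on $Y$, put $\gamma_\beta(\xi)=\mu_\beta(g_\beta\mid\tau^+,\xi)$. We need three estimates.

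First, reveal the spins of $Y$ one at a time and apply the induction hypothesis at each step. This gives

$$\mu_\beta(\xi\mid\tau^+)=\mu_{\beta_0}(\xi\mid\tau^+)(1+e_\xi),\qquad|e_\xi|\le(1+1/b)^b-1\le2.$$

Second, by the Markov property, $\gamma_\beta(\xi)$ involves only the spins within distance $R$ of $x$. It is one of finitely many ratios of exponential sums, with denominators positive at $\beta_0$. Hence $|\gamma_\beta(\xi)-\gamma_{\beta_0}(\xi)|\le C_R\delta$ for small $\delta$.

Third, $g_{\beta_0}$ is a decreasing function of the spins. By monotone coupling, the oscillation of $\gamma_{\beta_0}$ over $\xi$ is at most

$$e^{4d\beta_0}\sum_{y\sim x}\tfrac12\big[\mu_{\beta_0}(\sigma_y\mid\tau^+,\xi\equiv1)-\mu_{\beta_0}(\sigma_y\mid\tau^+,\xi\equiv-1)\big].$$

Apply (c), with $h$ encoding $\tau^+$, and with $h'$ infinite on $Y$ and zero elsewhere. By the Griffiths inequalities, each summand is then at most $\langle\sigma_0\rangle^+_{\Lambda_{R-2}}$. By (b), the oscillation is at most $Ce^{-cR}$.

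Both measures have total mass one, so

$$q_\beta-q_{\beta_0}=\sum_\xi\mu_\beta(\xi\mid\tau^+)\big(\gamma_\beta(\xi)-\gamma_{\beta_0}(\xi)\big)+\sum_\xi\mu_{\beta_0}(\xi\mid\tau^+)\,e_\xi\big(\gamma_{\beta_0}(\xi)-q_{\beta_0}\big).$$

The three estimates give $|q_\beta-q_{\beta_0}|\le3C_R\delta+2Ce^{-cR}$. Since $b$ is polynomial in $R$, we obtain (5.2) by choosing first $R$ large and then $\delta$ small. The empty pinning in (5.1) gives the lemma. ∎

### 5.2 Dilute spin glasses

The non-analyticity extends beyond ferromagnets. Give each edge an independent sign $J_{xy}\in\{\pm1\}$, with $\mathbb P(J_{xy}=1)>0$, and replace $t$ by $J_{xy}t$ in each factor of (2.1). Let $t_c$ still refer to the undiluted ferromagnet.

**Theorem 5.1.** *The conclusion of Theorem 3.6(ii) holds for this model.*

*Proof.* Let animals carry signs, multiply $w_A(p)$ by the probability of those signs, and discard sign patterns of probability zero. We have $(1-t)^{|E|}\le P_G(t)\le(1+t)^{|E|}$ on $[0,1)$. Thus $P_A$ has no zeros on $I$, and (2.3), Lemma 2.1(i) and Lemma 3.3 hold as before.

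The graphs of Lemma 3.1, with all signs positive, have positive weight. The count in (4.2) becomes a count with positive weights, so it is still non-zero. Subsection 4.2 and the proof of Theorem 3.6(ii) are unchanged. ∎

## Appendix A. Proof of Lemma 3.1

Fix $t_0\in(t_c,1)$. Constants below depend only on $d$ and $t_0$. Write $u_a=(3,a,0,\dots,0)$.

**Order along the side of a box.** We first record a standard consequence of (b) and (d). There is a $c_1>0$ such that, for every $J\ge1$, some box $H\subset\{x_1\ge3\}$ contains $u_0,\dots,u_J$ and satisfies, at $t=t_0$,

$$\langle\sigma_{u_0}\sigma_{u_a}\rangle_H\ge c_1,\qquad0\le a\le J. \tag{A.1}$$

For $d\ge3$, let $H$ be the translate of $S_N$ with centre $o=(N+3,0,\dots,0)$, where $N\ge J$ is large. Then (A.1) follows from (d) and the Griffiths inequality $\langle\sigma_u\sigma_v\rangle\ge\langle\sigma_u\sigma_o\rangle\langle\sigma_o\sigma_v\rangle$.

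For $d=2$, take $H=[3,N]\times[-N,N]$ with $N$ large. The left-hand side of (A.1) is the probability that $u_0$ and $u_a$ are connected in the free random-cluster measure on $H$. Put

$$R_j=[2^j,2^{j+2}]\times[0,2^j],\qquad Q_j=[2^{j+1},2^{j+2}]\times[-2^{j+1},2^{j+1}].$$

Take $j_0\le j_1$ with $2^{j_1}\ge J$. For $u\in\{u_0,u_a\}$ and $j_0\le j\le j_1$, require an open horizontal crossing of $u+R_j$ and an open vertical crossing of $u+Q_j$.

If one of these crossings fails, then a dual-open path joins one of $O(2^j)$ dual vertices to the boundary of a box of radius $2^{j-1}$ around it, and this box lies inside $H$. The dual model is subcritical. By comparison with wired boundary conditions and (b), the failure has probability at most $C2^je^{-c2^j}$. For a large fixed $j_0$, all the crossings therefore occur with probability at least $1/2$.

Require also that all edges of the two squares $u+[0,2^{j_0}]^2$ are open. By FKG and finite energy, the combined event has probability bounded below, uniformly in $J$ and $a$. The crossing of $u+Q_j$ meets those of $u+R_j$ and $u+R_{j+1}$, and the crossing of $u_0+Q_{j_1}$ meets that of $u_a+R_{j_1}$. So $u_0$ and $u_a$ are connected, which proves (A.1).

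**The graphs.** Let $v_a$ be the mirror image of $u_a$ in the hyperplane $x_1=0$. In the plane of the first two coordinates, let $\Gamma(a,s)$ be the path from $v_a$ to $u_a$ that runs in straight segments through

$$(-3,a),\ (-1,a),\ (-1,a+s),\ (1,a+s),\ (1,a),\ (3,a).$$

It has length $2s+6$. Given an even $\ell\ge6$, put

$$s=\frac{\ell-6}2,\qquad n=\lceil t_0^{-\ell}\rceil,\qquad a_i=i(s+3),$$

so that $1\le nt_0^\ell\le2$. Take $H$ as in (A.1) with $J=a_n$, and let $H'$ be its mirror image. Define

$$G^{(0)}=H\cup H'\cup\bigcup_{i=1}^n\Gamma(a_i,s),\qquad G^{(1)}=G^{(0)}\cup\Gamma(0,0),\qquad G^{(2)}=G^{(0)}\cup\Gamma(0,1).$$

In each of these graphs, distinct paths have no adjacent interior vertices, and the interior of a path is adjacent to the boxes only through its first and last edges. All three are thus connected induced subgraphs of $\mathbb Z^d$.

Averaging over the interior spins of a path of length $l$ from $v$ to $u$ produces the factor $1+t^l\sigma_u\sigma_v$. Let $\varphi(t)=\langle\sigma_{u_0}\sigma_{v_0}\rangle_{G^{(0)}}$, a rational function with denominator $P_{G^{(0)}}$. Then

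$$P_{G^{(1)}}=P_{G^{(0)}}\,(1+t^6\varphi),\qquad P_{G^{(2)}}=P_{G^{(0)}}\,(1+t^8\varphi). \tag{A.2}$$

**A transition of width $1/\ell$.** For $t\in(0,1)$, average over the interiors of the $n$ long paths and expand the resulting product. Since $H'$ is a copy of $H$,

$$\varphi(t)=\frac{\sum_St^{\ell|S|}\langle\sigma_{u_0}\sigma_S\rangle_H^2}{\sum_St^{\ell|S|}\langle\sigma_S\rangle_H^2}, \tag{A.3}$$

where $S$ runs over the subsets of $\{u_{a_1},\dots,u_{a_n}\}$ and $\sigma_S=\prod_{u\in S}\sigma_u$.

The denominator lies between $1$ and $\exp(nt^\ell)$. In the numerator the term $S=\emptyset$ vanishes by spin-flip symmetry, so the numerator is at most $\exp(nt^\ell)-1$. At $t=t_0$ the singletons contribute at least $nt_0^\ell c_1^2\ge c_1^2$, by (A.1).

Put $c_2=c_1^2e^{-2}$, and choose $K>0$ with $\exp(2e^{-K})-1\le c_2/2$. With $t_1=t_0e^{-K/\ell}$ we obtain

$$\varphi(t_0)\ge c_2,\qquad\varphi(t_1)\le c_2/2,\qquad|t_0-t_1|\le K/\ell. \tag{A.4}$$

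**The zeros.** Suppose that none of the three polynomials $P_{G^{(i)}}$ vanishes in the disc $|t-t_0|<\rho$, where $\rho\le\frac12\min(t_0,1-t_0)$. Then

$$\psi(t)=\frac{t^2\,(1+t^6\varphi(t))}{t^2-1}$$

is holomorphic in this disc. Since $\psi-1=(1+t^8\varphi)/(t^2-1)$, the identities (A.2) show that $\psi$ omits the values $0$ and $1$. Also $|\psi(t_0)|\le2/(1-t_0^2)$, because $0\le\varphi(t_0)\le1$.

By Schottky's theorem, a holomorphic function on a disc that omits $0$ and $1$ is bounded on the concentric disc of half the radius, by a constant that depends only on a bound for its value at the centre. Hence $|\varphi|\le M$ for $|t-t_0|\le\rho/2$, with $M$ independent of $\ell$ and $\rho$. Cauchy's estimate gives $|\varphi'|\le4M/\rho$ for $|t-t_0|\le\rho/4$.

Now take $\rho=C/\ell$ with $C>\max(4K,\,8MK/c_2)$, which is admissible for large $\ell$. Then

$$|\varphi(t_0)-\varphi(t_1)|\le\frac{4MK}C<\frac{c_2}2,$$

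in contradiction with (A.4). So one of the three polynomials has a zero within distance $C/\ell$ of $t_0$. ∎

## References

[1] M. Aizenman and D. J. Barsky. Sharpness of the phase transition in percolation models. *Comm. Math. Phys.* 108 (1987), 489–526.

[2] M. Aizenman, D. J. Barsky and R. Fernández. The phase transition in a general class of Ising-type models is sharp. *J. Stat. Phys.* 47 (1987), 343–374.

[3] T. Bodineau. Slab percolation for the Ising model. *Probab. Theory Related Fields* 132 (2005), 83–118.

[4] F. Comets, G. Giacomin and R. L. Greenblatt. Continuum limit of random matrix products in statistical mechanics of disordered systems. *Comm. Math. Phys.* 369 (2019), 171–219.

[5] L. D'Alimonte and L. Gassmann. Uniform analyticity of local observables in FK-percolation and analyticity of the Ising spontaneous magnetisation. arXiv:2604.18558.

[6] J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. *Probab. Theory Related Fields* 186 (2023), 477–492.

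[7] R. L. Dobrushin and S. B. Shlosman. Completely analytical interactions: constructive description. *J. Stat. Phys.* 46 (1987), 983–1014.

[8] H. von Dreifus, A. Klein and J. F. Perez. Taming Griffiths' singularities: infinite differentiability of quenched correlation functions. *Comm. Math. Phys.* 170 (1995), 21–39.

[9] H. Duminil-Copin, A. Raoufi and V. Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. *Ann. of Math.* 189 (2019), 75–99.

[10] P. Flajolet and R. Sedgewick. *Analytic Combinatorics*. Cambridge University Press, 2009.

[11] R. B. Griffiths. Nonanalytic behavior above the critical point in a random Ising ferromagnet. *Phys. Rev. Lett.* 23 (1969), 17–19.

[12] G. Grimmett. *The Random-Cluster Model*. Springer, 2006.

[13] A. J. E. M. Janssen and J. S. H. van Leeuwaarden. Dominant poles and tail asymptotics in the critical Gaussian many-sources regime. arXiv preprint, December 2015.

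[14] H. Kesten. Analyticity properties and power law estimates of functions in percolation theory. *J. Stat. Phys.* 25 (1981), 717–756.

[15] J. Liu, A. Sinclair and P. Srivastava. Fisher zeros and correlation decay in the Ising model. *J. Math. Phys.* 60 (2019), 103304.

[16] Q. Moulard and F. Toninelli. Dimers with layered disorder. arXiv:2507.11964.

[17] S. Ott. Weak mixing and analyticity of the pressure in the Ising model. *Comm. Math. Phys.* 377 (2020), 675–696; and Weak mixing and analyticity in random cluster and low temperature Ising models, arXiv preprint, 2020.

[18] H. Peters and G. Regts. On a conjecture of Sokal concerning roots of the independence polynomial. *Michigan Math. J.* 68 (2019), 33–55.

[19] T. Ransford. *Potential Theory in the Complex Plane*. Cambridge University Press, 1995.

[20] J. Siciak. Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of $\mathbb C^n$. *Ann. Polon. Math.* 22 (1969), 145–171.

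[21] A. D. Sokal. Chromatic roots are dense in the whole complex plane. *Combin. Probab. Comput.* 13 (2004), 221–261.

[22] A. Sütő. Weak singularity and absence of metastability in random Ising ferromagnets. *J. Phys. A* 15 (1982), L749–L752.

[23] T. Vojta. Rare region effects at classical, quantum and nonequilibrium phase transitions. *J. Phys. A* 39 (2006), R143–R205.

[24] J. Wolff. Sur les séries $\sum A_k/(z-\alpha_k)$. *C. R. Acad. Sci. Paris* 173 (1921).
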